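\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\bE}{\mathbf E}
\newcommand{\wh}{\widehat h}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
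\DeclareMathOperator{\Ran}{Ran}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Magnetic critical points and the full spectrum conjecture]{Critical points of magnetic eigenvalues of graphs and the full spectrum conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the ordered eigenvalues of a Hermitian matrix supported on a graph as functions of the phases of its entries. Alon, Berkolaiko and Goresky described the critical points of these functions and found their Morse indices, assuming that the matrix is generic, that the eigenvalue is simple, and that it avoids the spectrum of a certain principal submatrix. We remove all three assumptions and give formulas for the index and the nullity at every critical point. We deduce that a strict local minimum which does not touch the band below is global, and that it remains a lower bound when the phases are replaced by unitary matrices. Consequently the spectrum of the maximal abelian cover contains the spectrum of every cover, and is described by a system of polygon inequalities. This proves the full spectrum conjecture of Higuchi and Shirai. We also give a counterexample to the nodal universality conjecture for a fixed eigenvalue label.
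\end{abstract}

\maketitle

\section{Introduction}

\subsection{The graph and its magnetic torus}
Let $G=(V,E)$ be a finite connected simple graph with $n$ ordered vertices, and put $\beta=|E|-n+1$. Fix a real symmetric matrix $h$ indexed by $V$ whose off-diagonal entry $h_{rs}$ is nonzero exactly when $(rs)\in E$. Nothing else is assumed about $h$ unless we say so.

Let $\cA(G)$ be the space of real antisymmetric matrices that vanish off $E$. The matrices
\[
(h_\alpha)_{rs}=e^{i\alpha_{rs}}h_{rs},\qquad \alpha\in\cA(G),
\]
form a torus $\cP_h$, whose real points are the \emph{signings} of $h$. Conjugation by $\diag(e^{i\theta_r})$, called a \emph{gauge transformation}, replaces $\alpha$ by $\alpha+d\theta$, where $(d\theta)_{rs}=\theta_r-\theta_s$ on edges. The quotient $\cM_h$ of $\cP_h$ by gauge transformations is a torus of dimension $\beta$. The eigenvalues $\lambda_1\le\dots\le\lambda_n$ are continuous functions on it. We put $\lambda_0=-\infty$.

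Berkolaiko \cite{Ber} and Colin de Verdi\`ere \cite{CdV} expressed the Morse index of $\lambda_k$ at a signing through the nodal count, when the eigenvalue is simple and the eigenvector has no zeros. Critical points at which the eigenvector has zeros were studied by Alon and Goresky \cite{AG} and classified by Alon, Berkolaiko and Goresky \cite[Thm.~3.2]{ABG}. The index formula of \cite{ABG} requires that $h$ be generic, that the eigenvalue be simple, and that it not be an eigenvalue of a certain block $h_\alpha|G_{ZZ}$. The last two conditions can fail stably along the critical manifolds \cite[\S10]{ABG}. For multiple eigenvalues of general families, Berkolaiko and Zelenko \cite{BZ} reduced the Morse data of a nondegenerate critical point to one integer, the index along the stratum of constant multiplicity.

\subsection{Overview of results}
\begin{itemize}
\item Theorem~\ref{thm:main} extends \cite[Thm.~3.2]{ABG} to every $h$ and every critical point, smooth or not. It gives the nullity as well as the index, and it includes the integer that enters the theory of \cite{BZ}.
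\item Theorem~\ref{thm:well} shows that a strict local minimum of $\lambda_k$ at which $\lambda_{k-1}<\lambda_k$ is global, even among matrix-valued magnetic perturbations.
\item Theorem~\ref{thm:spec} determines the spectrum of the maximal abelian cover for every $h$. Corollary~\ref{cor:FSP} is the full spectrum conjecture.
\item Theorem~\ref{thm:edges} shows that for generic $h$ every spectral edge is attained on a single Morse--Bott manifold.
\end{itemize}

One part of the picture is less explicit than the rest. Some non-smooth critical points are carried only by vector-valued eigenfunctions. For these we express the index through the inertia of an explicit form on the vertices, but we do not enumerate the points. They cannot be found from the signings of principal submatrices, and on complete graphs they encode the existence of equiangular tight frames (\S\ref{sec:examples}).

\subsection{Motivation 1: Gaps in the spectrum of the maximal abelian cover}
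Let $\wh$ be the lift of $h$ to the maximal abelian cover of $G$. By Floquet theory,
\begin{equation}\label{eq:floquet}
\spec\wh=\bigcup_{\alpha}\spec h_\alpha=\bigcup_{k=1}^n\lambda_k(\cM_h).
\end{equation}
The intervals $\lambda_k(\cM_h)$ are the \emph{bands}. Higuchi and Shirai \cite{HS1,HS2} conjectured that the normalized Laplacian on this cover has spectrum $[0,2]$ whenever $G$ has minimum degree at least two; see \cite{FLP} for this formulation. They proved it when all degrees are even and for certain regular graphs of odd degree. The case $\beta=1$ is treated in \cite{FLP}. The regular case is listed as open in \cite{LMST}, and it is suggested in \cite[\S1.3]{ABG} that the Morse data might lead to a proof. We carry this out.

On the way we show that $\spec\wh$ contains the spectrum of every cover of $G$. For the point spectrum, Spier \cite{Spier}, building on \cite{LMST}, proved that the universal and maximal abelian covers have the same eigenvalues.

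The closest precedent for our local-to-global theorem is due to Berkolaiko, Canzani, Cox and Marzuola \cite{BCCM}. They work with a larger class of periodic graphs and with a simple eigenvalue whose eigenvector satisfies a non-vanishing condition. They show that a local extremum is global if it occurs at a symmetry point, if the dimension is at most two, or if the dimension is three and the extremum is nondegenerate. In their class this fails in higher dimensions. For maximal abelian covers we need no restriction on the dimension, the location or the zeros.

\subsection{Motivation 2: The nodal distribution}
The second question behind \cite{ABG} is whether the nodal count of the $k$-th eigenvector of a random signing is asymptotically Gaussian as $\beta\to\infty$, uniformly in $k$ and in the generic matrix $h$ \cite[Conj.~11.2]{ABG}. An earlier version, with $k$ also random, was refuted in \cite{AMU}. Proposition~\ref{prop:nodal} refutes the version with fixed $k$.

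\subsection{Origin of the methods}
We obtain the index by evaluating the inertia of one quadratic form in two ways. This use of Schur complements comes from \cite{BCCM,BK}. The critical sets are built as in \cite{AG,ABG}. Writing $h-\lambda$ as a signed sum of squares over the edges is a device used in \cite{CdV,BCCM}, and bracketing bands by deleting vertices appears in \cite{FLP}. Theorem~\ref{thm:spec} can be seen as a Hermitian relative of the Camion--Hoffman criterion \cite{CH} for all matrices with given moduli to be invertible. The new step in the passage from local to global is an induction on the part of the graph that is not adjacent to the support of an extremal eigenvector.

\section{Further notation and definitions}

Inner products are antilinear in the first argument. We write $n_-$ and $n_0$ for the numbers of negative and zero eigenvalues of a Hermitian matrix, and for the index and nullity of a real quadratic form. Sums over $e=(rs)\in E$ take each edge once, with $r<s$.

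\subsection{Critical points}\label{sub:crit}
Let $H\in\cP_h$ and let $\lambda$ be an eigenvalue of $H$, with eigenspace $\bE$ and orthogonal projection $P$ onto $\bE$. Put
\[
\nu=\dim\bE,\qquad \kappa=n_-(H-\lambda),
\]
so that $\lambda=\lambda_k(H)$ for $\kappa<k\le\kappa+\nu$. Let $R$ be the inverse of $H-\lambda$ on $\bE^\perp$, extended by zero on $\bE$. For $\gamma\in\cA(G)$ set $(H_\gamma)_{rs}=e^{i\gamma_{rs}}H_{rs}$ and $(\dot H_\gamma)_{rs}=i\gamma_{rs}H_{rs}$.

We call $[H]\in\cM_h$ \emph{critical} for $\lambda$ if no $P\dot H_\gamma P$ is positive definite on $\bE$. For $\nu=1$ this is the usual notion. For any $\nu$, a point that is not critical is topologically regular \cite[Thm.~1.5]{BZ}.

A \emph{critical eigenfunction of rank $m$} is a map $\psi:V\to\CC^m$ whose $m$ components are linearly independent vectors of $\bE$, such that
\begin{equation}\label{eq:z}
z_{rs}:=H_{rs}\ip{\psi_r}{\psi_s}\in\RR\qquad\text{for all }(rs)\in E.
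\end{equation}
Its \emph{nodal count} is $\phi=|\{e\in E: z_e>0\}|$. Matrices act on $\CC^m$-valued functions componentwise.

\subsection{The support}
Following \cite{ABG}, let $V_N=\{r:\psi_r\ne0\}$, let $V_{ZN}$ consist of the other vertices that have a neighbor in $V_N$, and let $V_{ZZ}$ be the rest. The edges with two, one and no endpoints in $V_N$ form the sets $E_{NN}$, $E_{ZN}$ and $E_{ZZ}$. The subgraphs induced by $V_N$ and $V_{ZZ}$ are $G_N$ and $G_{ZZ}$; either may be disconnected. A vertical bar denotes the corresponding principal submatrix. We put
\[
k_{ZZ}=n_-(H|G_{ZZ}-\lambda),\qquad
\delta=|E_{ZN}|-3|V_{ZN}|+|E_{ZZ}|-|V_{ZZ}|.
\]

For a list $b=(b_1,\dots,b_d)$ of nonzero vectors in $\CC^m$, the \emph{linkage space} is
\[
M(b)=\Big\{\omega\in\TT^d:\ \sum_j\omega_jb_j=0\Big\}\Big/\TT,
\]
where $\TT$ is the unit circle. Nonnegative numbers are the side lengths of a closed polygon, planar or not, exactly when twice the largest is at most their sum. We call this the \emph{polygon inequality}.

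\subsection{The Hessian}\label{sub:hess}
Given a critical eigenfunction, define the real linear map $B\gamma=\dot H_\gamma\psi$. Let $T=\ker PB\subset\cA(G)$, let $\rho$ be the real rank of $PB$, and put
\begin{equation}\label{eq:q}
q(\gamma)=-\sum_e z_e\gamma_e^2-\ip{B\gamma}{RB\gamma}.
\end{equation}
The space $d\RR^V$ lies in the radical of $q|T$ (\S\ref{sub:gauge}). We write $\ind$ and $\nul$ for the index and nullity of $q$ on $T/d\RR^V$.

If $\lambda$ is simple, then $\rho=0$ and $q$ is a positive multiple of the Hessian of the eigenvalue on $\cM_h$. At a non-smooth point satisfying the nondegeneracy condition (N) of \cite{BZ}, $q|T$ is a positive multiple of the Hessian along the stratum of constant multiplicity. Both facts are checked in \S\ref{sub:meaning}.

\subsection{The vertex forms}\label{sub:vertex}
For $u:V\to\CC^m$ and $e=(rs)$ put
\[
J_e(u)=\Im\big(H_{rs}\ip{u_r}{\psi_s}+H_{rs}\ip{\psi_r}{u_s}\big).
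\]
Let $E_0=\{e:z_e=0\}$. Let $W$ be the real subspace on which $J_e=0$ for all $e\in E_0$, and let $c$ be its real codimension. Define
\[
L(u)=\ip{u}{(H-\lambda)u}+\sum_{e\notin E_0}\frac{J_e(u)^2}{z_e}.
\]

In rank one there is a simpler form. Call $r\in V_{ZN}$ \emph{collinear} if the numbers $H_{rs}\psi_s$, $s\sim r$, lie on one real line $\ell_r\subset\CC$ through $0$. Let $V_C$ be the set of collinear vertices. Let $D$ be the real quadratic form $\ip{v}{(H-\lambda)v}$ on the subspace
\[
Y=\bigoplus_{r\in V_N}\RR\psi_r\ \oplus\ \bigoplus_{r\in V_C}\ell_r\ \oplus\ \CC^{V_{ZZ}}\ \subset\ \CC^V .
\]

\subsection{Unitary connections}
A \emph{connection} $U$ on a nonzero Hilbert space $\cK$ assigns unitary operators $U_{rs}=U_{sr}^*$ to the oriented edges. Its \emph{rank} is $\dim\cK$. It defines a self-adjoint operator on $\cK^V$,
\[
(h_Uu)_r=h_{rr}u_r+\sum_{s\sim r}h_{rs}U_{rs}u_s .
\]
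Connections of rank one give the matrices $h_\alpha$. The lift of $h$ to any covering graph, finite or infinite, has the form $h_U$ with permutation operators $U_{rs}$.

\subsection{Generic matrices}\label{sub:generic}
As in \cite[\S2.2]{ABG}, we call $h$ \emph{generic} if every signing of every principal submatrix has simple spectrum, and each of its eigenvectors is supported on exactly one whole component of the corresponding subgraph. Generic matrices are dense \cite[Prop.~2.3]{ABG}.

\section{Statement of results}

\subsection{Critical data}
\emph{Critical data of rank $m$} is a quadruple $(V_N,h_N,\psi_N,\lambda)$. Here $\emptyset\ne V_N\subset V$, $h_N\in\cP_{h|G_N}$, and $\psi_N$ is a nowhere vanishing critical eigenfunction of $h_N$ of rank $m$ with eigenvalue $\lambda$. Extend $\psi_N$ by zero to $\psi$ and put
\[
F=\{[H]\in\cM_h:\ H|G_N=h_N,\ H\psi=\lambda\psi\}.
\]
For $r\in V_{ZN}$ let $b_r$ be the list of vectors $h_{rs}\psi_s$ with $s\in V_N$, $s\sim r$.

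\begin{thm}\label{thm:main}
The following hold for every $h$.
\begin{enumerate}
\item A point is critical for $\lambda$ if and only if it lies in the set $F$ of some critical data with eigenvalue $\lambda$. There is a continuous surjection
\[
\TT^{|E_{ZZ}|-|V_{ZZ}|}\times\prod_{r\in V_{ZN}}M(b_r)\longrightarrow F .
\]
It is a homeomorphism if $G_N$ is connected, and it is always one-to-one over the points where $\lambda$ is simple. In rank one, $h_N$ may be taken to be a signing and $\psi_N$ real, and $F\ne\emptyset$ if and only if the moduli of each list $b_r$ satisfy the polygon inequality.
\item For every critical eigenfunction of rank $m$,
\begin{align}
\ind&=\phi+c+n_-(L|W)-2m\kappa-\rho,\label{eq:ind}\\
\nul&=|E_0|-c+n_0(L|W)+\rho-2m\nu-n+1.\label{eq:nul}
\end{align}
\item In rank one, and in particular at every critical point of a simple eigenvalue,
\begin{align}
\ind&=\phi+2|V_{ZN}|-|V_C|+n_-(D)-2\kappa-\rho,\label{eq:ind1}\\
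\nul&=\delta+|V_C|+n_0(D)+\rho-2\nu+1.\label{eq:nul1}
\end{align}
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:cases}
Let $\psi$ be a critical eigenfunction of rank one, and let $h_N=H|G_N$.
\begin{enumerate}
\item If $V_C=\emptyset$, then
\begin{equation}\label{eq:planar}
\ind=\phi+n_-(h_N-\lambda)+2|V_{ZN}|+2k_{ZZ}-2\kappa-\rho .
\end{equation}
\item Suppose that $h$ is generic and $\lambda=\lambda_k(H)=\lambda_{k_N}(h_N)$ is simple. With the nodal surplus $\sigma=\phi-(k_N-1)$,
\[
\ind=\sigma+2|V_{ZN}|-2(k-k_{ZZ}-k_N),\qquad
\nul=\delta+2n_0(H|G_{ZZ}-\lambda).
\]
\item If $H$ is a signing of an arbitrary $h$ and $\lambda=\lambda_k(H)$ is simple, then
\[
\ind=\phi-(k-1)+|V_{ZN}|+k_{ZZ}.
\]
\end{enumerate}
\end{cor}

\begin{rem}
For generic $h$ and rank one, $F$ is a manifold of dimension $\delta$ when it is nonempty \cite[Thm.~3.2(1)]{ABG}. So part (2) shows that the index formula of \cite{ABG} stays true when $\lambda\in\spec(H|G_{ZZ})$, and that these are exactly the simple points where the Hessian degenerates normally to $F$. Part (3) is the nodal magnetic theorem of \cite{Ber,CdV} for eigenvectors with arbitrary zeros. In any rank, \eqref{eq:ind} gives $|\ind-\phi|\le 2mn$, however many edges $G$ has.
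\end{rem}

We now pass from local to global statements. Maxima are covered by replacing $h$ with $-h$.

\begin{defn}
A \emph{well} of $\lambda_k$ at level $\lambda$ is a nonempty compact set $K\subset\cM_h$ such that $\lambda_{k-1}<\lambda_k=\lambda$ on $K$, and $\lambda_k>\lambda$ on $O\setminus K$ for some open $O\supset K$.
\end{defn}

A strict local minimum with $\lambda_{k-1}<\lambda_k$ is a well. If $\max\lambda_{k-1}<\min\lambda_k$, the set of all minimizers of $\lambda_k$ is a well.

\begin{thm}\label{thm:well}
Let $h$ be arbitrary and suppose that $\lambda_k$ has a well at level $\lambda$.
\begin{enumerate}
\item The number $\lambda$ is an eigenvalue of a signing of a principal submatrix of $h$.
\item For every connection $U$ of finite rank $p$,
\begin{equation}\label{eq:well}
n_-(h_U-\lambda)\le (k-1)p .
\end{equation}
In particular $\lambda$ is the global minimum of $\lambda_k$.
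\end{enumerate}
\end{thm}

Both conditions in the definition of a well are needed. The example in \cite[\S10.1]{ABG} has a non-strict local minimum of a simple eigenvalue that is not global. In \S\ref{sec:examples} each conclusion fails at a global minimum where $\lambda_{k-1}=\lambda_k$.

\begin{thm}\label{thm:spec}
For every $h$ and every $\lambda\in\RR$ the following are equivalent.
\begin{enumerate}
\item[(a)] $\lambda\in\spec\wh$.
\item[(b)] $\lambda\in\spec h_U$ for some connection $U$, of finite or infinite rank.
\item[(c)] There are numbers $x_r\ge0$, not all zero, and angles $\vartheta_{rs}=\vartheta_{sr}\in[0,\pi]$ such that at every vertex $r$
\begin{align}
\sum_{s\sim r}|h_{rs}|\,x_s\cos\vartheta_{rs}&=(\lambda-h_{rr})\,x_r,\label{eq:c1}\\
2\max_{s\sim r}|h_{rs}|\,x_s\sin\vartheta_{rs}&\le\sum_{s\sim r}|h_{rs}|\,x_s\sin\vartheta_{rs}.\label{eq:c2}
\end{align}
\end{enumerate}
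In particular, $\spec\wh$ contains the spectrum of the lift of $h$ to any cover of $G$. The theorem also holds for graphs with loops and multiple edges, in the form given in \S\ref{sub:multi}.
\end{thm}

\begin{cor}[Full spectrum conjecture]\label{cor:FSP}
Let $G$ be a finite connected graph, possibly with loops and multiple edges, with minimum degree at least two. Then the normalized Laplacian on its maximal abelian cover has spectrum $[0,2]$. The same holds for positive edge weights, provided that no edge carries more than half of the total weight at either of its endpoints. Loops are counted twice in degrees and total weights.
\end{cor}

For example, if $G$ is $d$-regular with $d\ge2$, the adjacency operator of its maximal abelian cover has spectrum $[-d,d]$.

\begin{thm}\label{thm:edges}
Let $h$ be generic and let $\lambda$ be a boundary point of $\spec\wh$. Then $\{[H]:\lambda\in\spec H\}$ is a single critical manifold $F$ of rank one. At every point of $F$ the eigenvalue $\lambda$ is simple, and its Hessian is definite in the directions normal to $F$.
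\end{thm}

\section{Proof of Theorem \ref{thm:main}}

\subsection{The critical sets}
The operators $P\dot H_\gamma P$ form a real subspace of the Hermitian operators on $\bE$. By separation, this subspace misses the open cone of positive definite operators if and only if it is orthogonal to some positive semidefinite $X\ne0$. Write $X=\sum_{j=1}^m\psi^j(\psi^j)^*$ with linearly independent $\psi^j\in\bE$, and let $\psi=(\psi^1,\dots,\psi^m)$. Then
\begin{equation}\label{eq:first}
\tr(X\dot H_\gamma)=\ip{\psi}{\dot H_\gamma\psi}=-2\sum_e\gamma_e\Im z_e .
\end{equation}
So $[H]$ is critical if and only if $H$ has a critical eigenfunction. Condition \eqref{eq:z} is empty outside $E_{NN}$. Restricting to the support and extending by zero therefore proves the first assertion of part (1). In rank one, choose the gauge in which $\psi$ is real. Then \eqref{eq:z} forces $H_{rs}=\pm h_{rs}$ on $E_{NN}$.

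Now fix critical data and suppose $H|G_N=h_N$. The equation $H\psi=\lambda\psi$ holds automatically on $V_N\cup V_{ZZ}$. At $r\in V_{ZN}$ it is the linkage equation for $b_r$, in the phases of the edges from $r$ to $V_N$. Different vertices $r$ involve different phases, and the phases on $E_{ZZ}$ are free. This gives the criterion for $F\neq\emptyset$.

Contract $V_N$ to a point, and choose a spanning tree of the resulting graph with one edge of $E_{ZN}$ at each $r\in V_{ZN}$ and $|V_{ZZ}|$ edges of $E_{ZZ}$. There is a unique gauge transformation, equal to $1$ on $V_N$, that removes the phases on this tree. The solutions so normalized form the product in part (1), which therefore maps onto $F$.

Suppose that two normalized solutions are related by a gauge transformation $g$. If $G_N$ is connected, then $g$ is constant on $V_N$ because it commutes with $h_N$. If $\lambda$ is simple, then $g$ is constant on $V_N$ because $g\psi$ is proportional to $\psi$. In either case the normalization makes $g$ constant on $V$, so the two solutions coincide. Since the product is compact, part (1) follows.

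\subsection{One form, two computations}
Fix a critical eigenfunction $\psi$. By \eqref{eq:first} and the eigenvalue equation, the function $(\gamma,u)\mapsto\ip{\psi+u}{(H_\gamma-\lambda)(\psi+u)}$ vanishes at the origin together with its differential. Its quadratic part is
\[
\cQ(\gamma,u)=\ip{u}{(H-\lambda)u}+2\Re\ip{u}{B\gamma}-\sum_ez_e\gamma_e^2 ,
\]
a real quadratic form on $\cA(G)\oplus(\CC^m)^V$. Collecting the two orientations of each edge gives
\begin{equation}\label{eq:BJ}
\Re\ip{u}{B\gamma}=-\sum_e\gamma_eJ_e(u).
\end{equation}

First we complete the square in $u$. With $u_0=Pu$ and $v=(1-P)u+RB\gamma$,
\begin{equation}\label{eq:way1}
\cQ=\ip{v}{(H-\lambda)v}+q(\gamma)+2\Re\ip{u_0}{PB\gamma}.
\end{equation}
The first term is a nondegenerate form on $(\bE^\perp)^m$ of real index $2m\kappa$, and $u_0$ ranges over a real space of dimension $2m\nu$. Lemma~\ref{lem:saddle}, applied to the last two terms, gives
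\begin{equation}\label{eq:in1}
n_-(\cQ)=2m\kappa+\rho+n_-(q|T),\qquad n_0(\cQ)=2m\nu-\rho+n_0(q|T).
\end{equation}

Next we complete the square in $\gamma$. By \eqref{eq:BJ},
\[
\cQ=-\sum_{e\notin E_0}z_e\Big(\gamma_e+\frac{J_e(u)}{z_e}\Big)^2+L(u)-2\sum_{e\in E_0}\gamma_eJ_e(u).
\]
In the shifted variables the first sum is nondegenerate of index $\phi$. The map $(J_e)_{e\in E_0}$ has kernel $W$ and rank $c$. So Lemma~\ref{lem:saddle} gives
\begin{equation}\label{eq:in2}
n_-(\cQ)=\phi+c+n_-(L|W),\qquad n_0(\cQ)=|E_0|-c+n_0(L|W).
\end{equation}

\subsection{Gauge directions and proof of part (2)}\label{sub:gauge}
Let $\theta\in\RR^V$ and $w=i\diag(\theta)\psi$. Direct calculation gives
\[
B\,d\theta=-(H-\lambda)w,\qquad J_e(w)=-z_e(d\theta)_e .
\]
Hence $d\theta\in T$ and $w\in W$. For $\gamma\in T$ and $u\in W$, the associated bilinear forms satisfy, by \eqref{eq:BJ},
\begin{align*}
q(d\theta,\gamma)&=-\sum_ez_e(d\theta)_e\gamma_e+\Re\ip{w}{B\gamma}=0,\\
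L(w,u)&=-\Re\ip{u}{B\,d\theta}-\sum_{e\notin E_0}(d\theta)_eJ_e(u)=0 .
\end{align*}
So $d\theta$ lies in the radical of $q|T$ and $w$ lies in the radical of $L|W$. In particular $\ind=n_-(q|T)$ and $\nul=n_0(q|T)-(n-1)$. Comparing \eqref{eq:in1} with \eqref{eq:in2} proves \eqref{eq:ind} and \eqref{eq:nul}.

\subsection{Proof of part (3)}
Let $m=1$. Then $E_0=E_{ZN}\cup E_{ZZ}$, and $J_e$ vanishes identically for $e\in E_{ZZ}$. For an edge joining $r\in V_{ZN}$ to $s\in V_N$ we have $J_e(u)=\pm\Im(\bar u_rH_{rs}\psi_s)$. So $W$ is defined by $u_r\in\ell_r$ for $r\in V_C$ and $u_r=0$ for $r\in V_{ZN}\setminus V_C$. Thus
\[
c=2|V_{ZN}|-|V_C|,\qquad W=Y\oplus\{i\diag(\theta)\psi:\theta\in\RR^V\}.
\]
The second summand has dimension $|V_N|$ and lies in the radical of $L|W$. If $v\in Y$ and $v_r=a_r\psi_r$ on $V_N$, then $J_{rs}(v)=\Im\big((a_r+a_s)z_{rs}\big)=0$ on $E_{NN}$. Hence $L|Y=D$, and
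\[
n_-(L|W)=n_-(D),\qquad n_0(L|W)=n_0(D)+|V_N| .
\]
Substitution in \eqref{eq:ind} and \eqref{eq:nul} proves part (3). \qed

\subsection{Proof of Corollary \ref{cor:cases}}\label{sub:cases}
Take $\psi$ and $h_N$ real. If $V_C=\emptyset$, then $Y=\RR^{V_N}\oplus\CC^{V_{ZZ}}$, and no edge joins $V_N$ to $V_{ZZ}$. So
\[
n_*(D)=n_*(h_N-\lambda)+2n_*(H|G_{ZZ}-\lambda),\qquad *\in\{-,0\},
\]
which gives (1).

If $h$ is generic, then $\lambda$ is a simple eigenvalue of $h_N$, so $G_N$ is connected. Also $V_C=\emptyset$. Indeed, at a collinear vertex $r$ a change of gauge at $r$ would make $H|(V_N\cup\{r\})$ a signing on a connected graph, with an eigenvector vanishing at $r$. Now (2) follows with $\nu=1$, $\rho=0$ and $\kappa=k-1$.

In (3) both $H$ and $\psi$ are real. Then $V_C=V_{ZN}$ and $Y=\RR^V\oplus i\RR^{V_{ZZ}}$, so $n_-(D)=k-1+k_{ZZ}$. \qed

\subsection{The meaning of $q$}\label{sub:meaning}
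Condition (N) of \cite{BZ} says that the orthogonal complement of $\{P\dot H_\gamma P\}$ among Hermitian operators on $\bE$ is spanned by a positive definite operator. It holds at every simple critical point. Under (N), the nearby points where the eigenvalue keeps multiplicity $\nu$ form a submanifold $S$ of codimension $\nu^2-1$ \cite[Prop.~1.9]{BZ}. Moreover $m=\nu$, so $PB\gamma=0$ is equivalent to $P\dot H_\gamma P=0$, and $\rho=\nu^2-1$.

Let $[H_{\gamma(t)}]$ be a smooth curve in $S$ with $\gamma(0)=0$, eigenvalue $\lambda(t)$ and eigenprojection $P(t)$. Put $\psi(t)=P(t)\psi$. Then
\[
(\lambda(t)-\lambda)\|\psi(t)\|^2=t^2\cQ\big(\gamma'(0),\psi'(0)\big)+O(t^3).
\]
So $\lambda'(0)=0$, and differentiating the eigenvalue equation gives $(H-\lambda)\psi'(0)+B\gamma'(0)=0$. Therefore $\gamma'(0)\in T$, and \eqref{eq:way1} gives $\cQ(\gamma'(0),\psi'(0))=q(\gamma'(0))$. By dimension, $T/d\RR^V$ is the tangent space of $S$, and the Hessian along $S$ is $2q/\|\psi\|^2$. When $\nul=0$, our $\ind$ is thus the integer $\mu$ that determines the local Morse polynomial in \cite[Thm.~1.12]{BZ}.

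\section{Proof of Theorems \ref{thm:well} and \ref{thm:edges}: local minima are global}

\begin{lem}\label{lem:min}
Let $[H]$ be a local minimum of $\lambda_k$ with $\lambda_{k-1}(H)<\lambda_k(H)=\lambda$. Then every eigenvector $\psi\in\bE$ is a critical eigenfunction of rank one, with $\rho=0$ and $\ind=0$.
\end{lem}

\begin{proof}
Fix $\gamma$, and let $\ddot H_\gamma$ be the second derivative of $H_{t\gamma}$ at $t=0$. For small $t$ the compression of $H_{t\gamma}-\lambda$ to $\bE^\perp$ is invertible and has $k-1$ negative eigenvalues. Its Schur complement is the operator on $\bE$
\[
S(t)=tP\dot H_\gamma P+t^2P\big(\tfrac12\ddot H_\gamma-\dot H_\gamma R\dot H_\gamma\big)P+O(t^3),
\]
and $n_-(H_{t\gamma}-\lambda)=k-1+n_-(S(t))$. At a local minimum the left side is at most $k-1$. So $S(t)\ge0$ for small $t$ of both signs, which forces $P\dot H_\gamma P=0$. By \eqref{eq:first}, $\psi$ is critical, and $\rho=0$. Finally $0\le\ip{\psi}{S(t)\psi}=t^2q(\gamma)+O(t^3)$.
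\end{proof}

The lemma and Theorem~\ref{thm:main}(1) prove Theorem~\ref{thm:well}(1).

\begin{lem}\label{lem:bracket}
Let $(V_N,h_N,\psi_N,\lambda)$ be critical data of rank one, and let $U$ be a connection of finite rank $p$. Then
\begin{align}
n_-(h_U|G_N-\lambda)&\le p\phi,\label{eq:br1}\\
n_-(h_U-\lambda)&\le n_-(h_U|G_N-\lambda)+p|V_{ZN}|+n_-(h_U|G_{ZZ}-\lambda).\label{eq:br2}
\end{align}
\end{lem}

\begin{proof}
Take $h_N$ and $\psi$ real, and define $U'_{rs}=\pm U_{rs}$ on $E_{NN}$ by $h_{rs}U_{rs}=(h_N)_{rs}U'_{rs}$. The eigenvalue equation gives $\sum_{s\sim r}z_{rs}=(\lambda-h_{rr})\psi_r^2$. Hence, for $u:V_N\to\CC^p$,
\begin{equation}\label{eq:squares}
\ip{u}{(h_U|G_N-\lambda)u}=-\sum_{(rs)\in E_{NN}}z_{rs}\Big\|\frac{u_r}{\psi_r}-U'_{rs}\frac{u_s}{\psi_s}\Big\|^2 .
\end{equation}
The terms with $z_{rs}>0$ vanish on a subspace of codimension at most $p\phi$, which proves \eqref{eq:br1}. Deleting $V_{ZN}$ removes $p|V_{ZN}|$ dimensions and leaves the direct sum of the blocks on $V_N$ and $V_{ZZ}$. So \eqref{eq:br2} is Cauchy interlacing.
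\end{proof}

Call $h$ \emph{noncollinear} if $V_C=\emptyset$ for every critical eigenfunction of rank one of every $H\in\cP_h$. Generic matrices are noncollinear by \S\ref{sub:cases}.

\begin{lem}\label{lem:dense}
For fixed off-diagonal entries, almost every choice of the diagonal makes $h$ noncollinear.
\end{lem}

\begin{proof}
Suppose that $r$ is a collinear vertex for an eigenvector with support $V_N$. After a change of gauge, there are a signing $h'$ and a real $\psi$, nowhere zero on $V_N$, with
\[
\sum_{s\in V_N}h'_{rs}\psi_s=0,\qquad
h_{ss}=\lambda-\sum_{t\in V_N\setminus\{s\}}h'_{st}\frac{\psi_t}{\psi_s}\quad(s\in V_N).
\]
Fix $V_N$, $r$ and the signs. The first equation is nontrivial, so the pairs consisting of $\lambda$ and the line through $\psi$ form a manifold of dimension $|V_N|-1$, possibly empty. By the second equation, $(h_{ss})_{s\in V_N}$ lies in a smooth image of this manifold. That image is a null set, and there are finitely many choices of $V_N$, $r$ and the signs.
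\end{proof}

\subsection{Proof of Theorem \ref{thm:well}(2)}\label{sub:induction}
We use induction on $n$, assuming the statement for all matrices on connected graphs with fewer vertices. Let $K$ be the well. After shrinking $O$, we have $\lambda_{k-1}<\lambda$ on $\overline O$ and $\lambda_k>\lambda$ on $\overline O\setminus K$.

\emph{Step 1: $h$ is noncollinear.} Take $[H]\in K$ and an eigenvector $\psi$ for $\lambda$. It is critical by Lemma~\ref{lem:min}. Let $\mathcal C\subset\cP_h$ be the torus of matrices that agree with $H$ outside $E_{ZZ}$. Every $H'\in\mathcal C$ satisfies $H'\psi=\lambda\psi$. If in addition $[H']\in O$, then $\lambda_{k-1}(H')<\lambda$ forces $\lambda_k(H')\le\lambda$, so $[H']\in K$. Thus the matrices of $\mathcal C$ that lie over $K$ form a nonempty, open and closed subset. Since $\mathcal C$ is connected, all of it lies over $K$.

So Lemma~\ref{lem:min} applies to every $H'\in\mathcal C$. With $\ind=\rho=0$ and $\kappa=k-1$, formula \eqref{eq:planar} becomes
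\[
0=\big[\phi-n_-(h_N-\lambda)\big]+2\big[n_-(h_N-\lambda)+|V_{ZN}|+n_-(H'|G_{ZZ}-\lambda)-(k-1)\big].
\]
Both brackets are nonnegative by Lemma~\ref{lem:bracket} with $p=1$. Hence both vanish, and
\begin{equation}\label{eq:tight}
k-1=\phi+|V_{ZN}|+n_-(H'|G_{ZZ}-\lambda)\qquad\text{for all }H'\in\mathcal C .
\end{equation}

The phases on the edges of $G_{ZZ}$ vary freely in $\mathcal C$. Therefore, for each component $\Gamma$ of $G_{ZZ}$, the number $j_\Gamma=n_-(h_\alpha|\Gamma-\lambda)$ does not depend on $\alpha$. We claim that
\[
n_-(h_U|\Gamma-\lambda)\le p\,j_\Gamma .
\]
This is trivial if $j_\Gamma$ is the number of vertices of $\Gamma$. Otherwise $\lambda_{j_\Gamma}<\lambda\le\lambda_{j_\Gamma+1}$ on the whole magnetic torus of $\Gamma$. The minimizers of $\lambda_{j_\Gamma+1}$ then form a well at a level at least $\lambda$, and the claim follows from the induction hypothesis.

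Lemma~\ref{lem:bracket}, the claim and \eqref{eq:tight} give
\[
n_-(h_U-\lambda)\le p\Big(\phi+|V_{ZN}|+\sum_\Gamma j_\Gamma\Big)=(k-1)p .
\]

\emph{Step 2: $h$ is arbitrary.} By compactness there is $\eta>0$ such that $\lambda_{k-1}\le\lambda-3\eta$ on $\overline O$ and $\lambda_k\ge\lambda+3\eta$ on $\partial O$, which may be empty. Let $0<\epsilon<\eta$. By Lemma~\ref{lem:dense}, there is a noncollinear $h'$ that differs from $h$ only on the diagonal, with $\|h'-h\|<\epsilon$. We identify the two magnetic tori through $\alpha$.

Let $\lambda'$ be the minimum of $\lambda_k(h'_\alpha)$ on $\overline O$. Then $|\lambda'-\lambda|<\epsilon$, the minimum is not attained on $\partial O$, and $\lambda_{k-1}(h'_\alpha)<\lambda'$ on $\overline O$. So the minimizers form a well for $h'$. Step 1 gives $\lambda_{(k-1)p+1}(h'_U)\ge\lambda'$, whence $\lambda_{(k-1)p+1}(h_U)\ge\lambda-2\epsilon$. Letting $\epsilon\to0$ proves \eqref{eq:well}. \qed

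\subsection{Proof of Theorem \ref{thm:edges}}
Replacing $h$ by $-h$ if necessary, we have $\max\lambda_{k-1}<\lambda=\min\lambda_k$ for some $k$. The set $K=\{[H]:\lambda\in\spec H\}$ is then the set of minimizers of $\lambda_k$, which is a well.

Take $[H]\in K$, and choose $\psi\in\bE$ whose support contains the support of every vector of $\bE$. By Lemma~\ref{lem:min}, $\psi$ gives critical data of rank one, and restriction embeds $\bE$ into $\ker(h_N-\lambda)$. By genericity $\lambda$ is simple and $G_N$ is connected. The corresponding set $F$ lies in $K$, and \eqref{eq:tight} holds.

Next, $\lambda\notin\spec(h_\alpha|G_{ZZ})$ for all $\alpha$. Otherwise $\lambda$ would be the level of a well on some component $\Gamma$ of $G_{ZZ}$. By Theorem~\ref{thm:well}(1) it would be an eigenvalue of a signing of $h|I$ for some $I\subset V_{ZZ}$. No edge joins $I$ to $V_N$, so a signing of $h|(V_N\cup I)$ would have a double eigenvalue, contrary to genericity. Corollary~\ref{cor:cases}(2) now gives $\nul=\delta=\dim F$ along $F$. Since $\ind=0$, the Hessian is positive definite normally to $F$.

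It remains to show that every $[H']\in K$ lies in $F$. Write $H'=h_U$ with $U$ of rank one, and impose the following linear conditions on $u\in\CC^V$:
\begin{itemize}
\item $u$ vanishes on $V_{ZN}$;
\item the $\phi$ terms of \eqref{eq:squares} with $z_{rs}>0$ vanish;
\item $u|V_{ZZ}$ is orthogonal to the eigenvectors of $H'|G_{ZZ}$ with eigenvalues below $\lambda$.
\end{itemize}
By \eqref{eq:tight} these are $k-1$ conditions. So they are met by some $u\ne0$ in the span of the first $k$ eigenvectors of $H'$. For this $u$ the number $\ip{u}{(H'-\lambda)u}$ is both nonpositive and nonnegative. It follows that $H'u=\lambda u$, that $u|V_{ZZ}=0$, and that every term of \eqref{eq:squares} vanishes. As $G_N$ is connected, $|u_r/\psi_r|$ is a nonzero constant on $V_N$. Gauging away the phases of $u_r/\psi_r$ turns $H'|G_N$ into $h_N$ and $u$ into a multiple of $\psi$. Thus $[H']\in F$. \qed

\section{Proof of Theorem \ref{thm:spec}: spectra of covers}

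Signs can be absorbed into the connection, so we may assume $h_{rs}>0$ on edges. The implication (a)$\Rightarrow$(b) follows from \eqref{eq:floquet}.

\subsection{From (b) to (c)}
Choose unit vectors $u^{(j)}\in\cK^V$ with $(h_U-\lambda)u^{(j)}\to0$, and regard $\cK$ as a real Hilbert space. Pass to a subsequence along which, at each vertex $r$, the Gram matrix of $u^{(j)}_r$ and the vectors $U_{rs}u^{(j)}_s$, $s\sim r$, converges. The limit is the Gram matrix of Euclidean vectors $a_r$ and $a_{rs}$. With $x_r=|a_r|$, they satisfy
\[
\sum_rx_r^2=1,\qquad |a_{rs}|=x_s,\qquad a_r\cdot a_{rs}=a_s\cdot a_{sr},\qquad
\sum_{s\sim r}h_{rs}a_{rs}=(\lambda-h_{rr})a_r .
\]
If $x_rx_s>0$, let $\vartheta_{rs}$ be the angle between $a_r$ and $a_{rs}$; it equals $\vartheta_{sr}$. Otherwise put $\vartheta_{rs}=\pi/2$.

If $x_r>0$, the component of the last equation along $a_r$ is \eqref{eq:c1}. The orthogonal component is a closed polygon with sides $h_{rs}x_s\sin\vartheta_{rs}$, which gives \eqref{eq:c2}. If $x_r=0$, then \eqref{eq:c1} is trivial, and the equation itself is such a polygon.

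\subsection{From (c) to a connection of rank two}
By \eqref{eq:c2}, at each vertex $r$ there are $\omega_{rs}\in\TT$ with
\[
\sum_{s\sim r}h_{rs}x_s\,\omega_{rs}\sin\vartheta_{rs}=0 .
\]
No relation between $\omega_{rs}$ and $\omega_{sr}$ is required. The matrices
\[
U_{rs}=\begin{pmatrix}\cos\vartheta_{rs}&\bar\omega_{sr}\sin\vartheta_{rs}\\[2pt]
\omega_{rs}\sin\vartheta_{rs}&-\omega_{rs}\bar\omega_{sr}\cos\vartheta_{rs}\end{pmatrix}
\]
are unitary and satisfy $U_{sr}=U_{rs}^*$. By \eqref{eq:c1}, the function $u_r=(x_r,0)^t$ solves $h_Uu=\lambda u$.

\subsection{From a connection of finite rank to (a)}
Suppose $\lambda\notin\spec\wh$, and let $U$ have finite rank $p$. Since $\cM_h$ is connected, there is $j$ such that $\lambda_j<\lambda<\lambda_{j+1}$ everywhere, where $\lambda_{n+1}=+\infty$. If $j<n$, the minimizers of $\lambda_{j+1}$ form a well, and Theorem~\ref{thm:well} gives
\[
\lambda_{jp+1}(h_U)\ge\min\lambda_{j+1}>\lambda .
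\]
If $j>0$, the same theorem applied to $-h$ gives $\lambda_{jp}(h_U)\le\max\lambda_j<\lambda$. So $\lambda\notin\spec h_U$. With the previous paragraph this proves (c)$\Rightarrow$(a), and completes the proof for simple graphs.

\subsection{Loops and multiple edges}\label{sub:multi}
In a multigraph, each vertex has a real potential $h_{rr}$ and each edge $e$ has its own real weight $h_e\ne0$. The sums and maxima over $s\sim r$ run over the oriented edges that leave $r$, and a loop gives two of these. The proofs of (a)$\Rightarrow$(b)$\Rightarrow$(c) and the construction in rank two are unchanged.

For the remaining implication fix $\lambda$. Replace each edge $e$ from $r$ to $s$ by a path $r,a,b,s$ with weights $1,-1/h_e,1$, and give $a$ and $b$ the potential $\lambda$. This defines a matrix $h'$ on a simple graph. For a connection $U'$ on that graph, the eigenvalue equations at $a$ and $b$ read
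\[
u_b=h_eU'_{ba}U'_{ar}u_r,\qquad u_a=h_eU'_{ab}U'_{bs}u_s .
\]
Substituting them turns $h'_{U'}u=\lambda u$ into $h_Uu=\lambda u$, where $U_e=U'_{ra}U'_{ab}U'_{bs}$. Every $U$ arises from some $U'$ of the same rank. So if $\lambda$ is an eigenvalue in rank two for $h$, it is one in rank two for $h'$. By the simple case it is one in rank one for $h'$, and hence for $h$. \qed

\subsection{Proof of Corollary \ref{cor:FSP}}
Let $c_e>0$ be the edge weights and $m_r$ the total weight at $r$. The normalized Laplacian on the cover is unitarily equivalent to $1-\wh$, where the potential is zero and $h_e=c_e/\sqrt{m_rm_s}$ for an edge $e$ from $r$ to $s$. Its spectrum lies in $[0,2]$.

Given $\lambda\in[-1,1]$, take $x_r=\sqrt{m_r}$ and take every angle equal to $\arccos\lambda$. Then $h_ex_s=c_e/\sqrt{m_r}$, and these numbers sum to $x_r$ over the edges leaving $r$. So \eqref{eq:c1} holds. Inequality \eqref{eq:c2} follows from $2c_e\le m_r$, which for unit weights says that every degree is at least two. By Theorem~\ref{thm:spec}, $\lambda\in\spec\wh$. \qed

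\section{Examples}\label{sec:examples}

These examples show what changes at a minimum where two bands touch. Let $A$ be the adjacency matrix of the complete graph $K_n$, and let $1\le k<n$. Since $\tr A_\alpha=0$ and $\tr A_\alpha^2=n(n-1)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:welch}
\lambda_k(A_\alpha)\ \ge\ \frac1k\sum_{j\le k}\lambda_j(A_\alpha)\ \ge\ -\sqrt{\frac{(n-1)(n-k)}{k}} .
\end{equation}
Equality holds throughout exactly when $\lambda_1=\dots=\lambda_k<\lambda_{k+1}=\dots=\lambda_n$. In that case $\lambda_n-A_\alpha$ is the Gram matrix of an equiangular tight frame of $n$ vectors in $\CC^k$. Conversely, every such frame gives equality after scaling; this is the standard correspondence, see \cite{SH}. Finding the lower edge of the $k$-th band of $K_n$ therefore decides whether such a frame exists.

\subsection{A critical value that does not come from a signing}
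Let $n=4$ and $k=2$. There is a skew-symmetric $4\times4$ matrix $C$ with off-diagonal entries $\pm1$ and $C^2=-3$. The matrix $iC\in\cP_A$ attains \eqref{eq:welch}, so $\min\lambda_2=-\sqrt3$. The signings of principal submatrices of $A$ have eigenvalues in $\{0,\pm1,\pm2,\pm3,\pm\sqrt5\}$. By continuity, for all $h$ near $A$, including generic ones, $\min\lambda_2$ is not an eigenvalue of such a signing. It is a critical value carried only by data of rank at least two.

\subsection{A band edge that a connection can cross}
Let $n=5$ and $k=2$. There are no five equiangular lines in $\CC^2$, since they would be five equidistant points on a sphere in $\RR^3$. So $\min\lambda_2>-\sqrt6$.

Take unit vectors $v_1,\dots,v_5\in\RR^4$ forming a regular simplex, and four anticommuting Hermitian involutions $\Gamma_1,\dots,\Gamma_4$ of $\CC^4$. The projections $P_r=\frac12(1+v_r\cdot\Gamma)$ have rank two and satisfy
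\[
\sum_rP_r=\tfrac52,\qquad P_rP_sP_r=\tfrac38P_r\quad(r\ne s).
\]
Let $I_r:\CC^2\to\Ran P_r$ be isometries. Then $U_{rs}=-\sqrt{8/3}\,I_r^*I_s$ is a connection of rank two. The block matrix $(I_r^*I_s)$ has the eigenvalue $5/2$ with multiplicity four, so $A_U$ has the eigenvalue $-\sqrt6$ with multiplicity four. Thus \eqref{eq:well} fails at $\lambda=\min\lambda_2$.

\section{Non-universality of the nodal distribution}

Let $h$ be generic and let $h'$ be a uniformly random signing. The nodal surplus $\sigma(h',k)$ is the nodal count of the $k$-th eigenvector of $h'$ minus $k-1$. Let $\Sigma(h',k)$ be this variable normalized to have mean $0$ and variance $1$. Conjecture~11.2 of \cite{ABG} states that the Kolmogorov--Smirnov distance from $\Sigma(h',k)$ to the standard normal law tends to zero, uniformly in $k$, along every sequence of graphs and generic matrices with $\beta\to\infty$. In the example below, a single sign decides whether the polygon inequality of Theorem~\ref{thm:main}(1) holds at many vertices at once.

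\begin{prop}\label{prop:nodal}
For each $M\ge1$ there is a generic matrix on a graph with $\beta=2M+1$ for which $\sigma(h',1)$ is distributed as the equal mixture of $\mathrm{Bin}(M,\frac34)$ and $1+\mathrm{Bin}(2M,\frac12)$. As $M\to\infty$, $\Sigma(h',1)$ converges in distribution to the uniform law on $\{-1,1\}$.
\end{prop}

\begin{proof}
Take a triangle $\{1,2,3\}$ and $M$ outer vertices, each joined to all three of its vertices. Let the diagonal be zero, let $h_{12}=h_{13}=-2$ and $h_{23}=-1$, and let $(h_{r1},h_{r2},h_{r3})=\epsilon(3,2,2)$ for outer $r$. A random signing of the triangle is gauge equivalent, with probability $\frac12$ each, to
\[
C_\pm=\begin{pmatrix}0&-2&-2\\-2&0&\mp1\\-2&\mp1&0\end{pmatrix}.
\]
The lowest eigenvalue of $C_\pm$ is simple and equals $-(\sqrt{33}\pm1)/2$. Its eigenvector is $(x_\pm,1,1)$, where $x_\pm=(\sqrt{33}\mp1)/4$. Note that $3<3x_+<4<3x_-$.

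Choose $\epsilon$ small, depending on $M$, and then replace $h$ by a sufficiently close generic matrix. Condition on the signing of the triangle. For every choice of the other signs, the first eigenvector $\psi$ of $h'$ is close on the triangle to that of the signed triangle, so we may normalize it to have a fixed sign pattern there. The signs of the $3M$ numbers $t_{rs}=h'_{rs}\psi_s$, with $r$ outer and $s\in\{1,2,3\}$, are then independent and uniform. For each $r$ their moduli are nearly proportional to $(3x_\pm,2,2)$. Also
\[
\psi_r=\frac{t_{r1}+t_{r2}+t_{r3}}{\lambda_1-h_{rr}},\qquad \lambda_1<h_{rr}.
\]
So the edge $(rs)$ is counted exactly when $t_{rs}$ and $t_{r1}+t_{r2}+t_{r3}$ have opposite signs.

For $C_+$ the moduli satisfy the strict triangle inequalities, so the sum has the sign of the majority. Each outer vertex contributes $1$ with probability $\frac34$ and $0$ otherwise, and the triangle contributes $0$. For $C_-$ the sum has the sign of $t_{r1}$. Each outer vertex contributes $\mathrm{Bin}(2,\frac12)$, and the triangle contributes $1$. This proves the first assertion.

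The bounded variable $\sigma(h',1)/M$ therefore converges in distribution to the uniform law on $\{\frac34,1\}$, and its mean and variance converge too. The second assertion follows.
\end{proof}

The example has unbounded degrees and very unequal weights. It does not decide the question for the $3$-regular graphs tested in \cite{ABG}.

\appendix
\section{Inertia of a constrained form}

The following fact is standard; we include the proof.

\begin{lem}\label{lem:saddle}
Let $a$ be a quadratic form on a finite-dimensional real space $X$, and let $C:X\to Z$ be a linear map of rank $\rho$ to a Euclidean space. The form $\tilde a(x,z)=a(x)+2\ip{z}{Cx}$ on $X\oplus Z$ satisfies
\[
n_-(\tilde a)=n_-(a|\ker C)+\rho,\qquad n_0(\tilde a)=n_0(a|\ker C)+\dim Z-\rho .
\]
\end{lem}

\begin{proof}
Write $X=\ker C\oplus X_1$ and $x=x_0+x_1$. In terms of the associated bilinear form, $a(x)-a(x_0)=a(x+x_0,x_1)$. Since $C$ is injective on $X_1$, there is a linear map $\Lambda:X\to\Ran C$ with $a(x+x_0,y)=2\ip{\Lambda x}{Cy}$ for all $y\in X_1$. With $z'=z+\Lambda x$ we get $\tilde a=a(x_0)+2\ip{z'}{Cx_1}$. The last term has $\rho$ positive, $\rho$ negative and $\dim Z-\rho$ zero eigenvalues on $X_1\oplus Z$.
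\end{proof}

\end{document}
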